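\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diam}{{\rm diam}}

\begin{document}

\title{$H$-coloring transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $H$-coloring of a bipartite graph is pure if it sends one class into $A$ and the other into $B$, where $A$ and $B$ are completely joined sets of vertices of $H$. Engbers and Galvin proved that almost every $H$-coloring of a high-dimensional even torus of fixed side is nearly pure, and suggested that this should persist on graphs with modest expansion. Long-range order of this kind has since been found on $\Z^d$ and on some other families, by arguments tied to their geometry.

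We show that transitivity and large degree suffice, unless the graph is one-dimensional. For every finite $H$, the $H$-colorings of every bipartite Cayley graph of degree at least $|V(H)|^{C}$ have long-range order, provided that the group is infinite and not virtually cyclic. This condition on the group cannot be dropped. Proper colorings and independent sets therefore have multiple Gibbs measures on all such graphs. These include the spread-out lattices in every dimension $d\ge2$, where long-range order was predicted by Peled and Spinka. We also prove a version for finite vertex-transitive graphs.

The proof counts no contours and uses no reflection positivity. Its main step is a decision tree that locates the boundaries between phases, at an entropy cost controlled by a convex potential.
\end{abstract}

\section{Introduction and statement of results}\label{sec-intro}

Let $G=(V,E)$ be a connected, simple, $\Delta$-regular bipartite graph with classes $\cE$ and $\cO$. Let $H$ be a finite graph, with loops allowed, that has $q\ge2$ vertices (the {\em colors}) and at least one edge. An {\em $H$-coloring} of $G$ is a map $f:V\to V(H)$ taking edges to edges, and $\Hom(G,H)$ is the set of these maps. Proper colorings, independent sets and Widom--Rowlinson configurations are all examples. When $G$ is infinite, a {\em Gibbs measure} is a probability measure on $\Hom(G,H)$ under which, given the colors outside any finite set, the colors inside it are uniform among the legal choices.

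Write $A\sim B$ if every color in $A$ is adjacent to every color in $B$, and let $\eta$ be the maximum of $|A||B|$ subject to $A\sim B$. We call a pair $P=(A,B)$ attaining the maximum a {\em pattern}, and write $\cM(H)$ for the set of patterns. Put $L_P(v)=A$ for $v\in\cE$ and $L_P(v)=B$ for $v\in\cO$. Any choice of colors from these lists is an $H$-coloring. A vertex with $f(v)\notin L_P(v)$ is a {\em $P$-defect} of $f$.

Building on entropy arguments of Kahn \cite{Kahn1,Kahn2}, Engbers and Galvin \cite{EG} showed that for fixed even $m$ and large $d$, almost every $H$-coloring of the torus $\Z_m^d$ has few defects with respect to some pattern. They expected the same on connected graphs with reasonable expansion. They also asked for results on infinite graphs, where the question becomes one about Gibbs measures.

Progress has come one family of graphs at a time. Jenssen and Keevash \cite{JK} gave a very precise description for tori of fixed side. There are also results for the middle layers of the hypercube \cite{LMP} and for strong expanders \cite{JKP}. On $\Z^d$ with $d$ large, long-range order was proved for independent sets by Galvin and Kahn \cite{GK}, and for proper $3$-colorings by Peled \cite{Peled} and by Galvin, Kahn, Randall and Sorkin \cite{GKRS}. Peled and Spinka then treated proper $q$-colorings \cite{PS1}, and all $H$ whose patterns are equivalent under symmetry \cite{PS2}. Their results also cover products of a lattice with even cycles. These proofs rest on approximating contours, using the local geometry of the lattice. Even for the spread-out lattices, long-range order is left as a problem in \cite[Section 1.2]{PS1}.

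More is known for independent sets. Cannon, Helmuth and Perkins \cite{CHP} prove phase coexistence at large fugacity under isoperimetric and cycle-space hypotheses. Hadas and Peled \cite{HP} treat finite graphs with local and global expansion, and pass to $\Z^d$ by reflection positivity.

For percolation and the Ising model the picture is complete. Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} proved that there is a phase transition on every transitive graph of superlinear growth, and Easo, Severo and Tassion \cite{EST} found a second proof. Our purpose is to obtain such a theorem for $H$-colorings. These models generally have no correlation inequalities. They also have no temperature to lower, since their order is driven by entropy.

For finite $U\subseteq V$, let $\Omega_P(U)$ be the set of $H$-colorings of $G[U]$ in which no vertex with a neighbor outside $U$ is a $P$-defect. Throughout, $C_0$ is a sufficiently large absolute constant.

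\begin{thm}\label{thm-infinite}
Let $G$ be a bipartite Cayley graph, of degree $\Delta\ge q^{C_0}$, of an infinite group that is not virtually cyclic. There is a non-empty set $\cM_G(H)\subseteq\cM(H)$, closed under $(A,B)\mapsto(B,A)$ and under the automorphisms of $H$, such that the following hold for each $P\in\cM_G(H)$.
\begin{enumerate}
\item For every finite $U\subseteq V$ and $v\in U$, if $f$ is uniform on $\Omega_P(U)$ then
$$
\Pr\left(f(v)\notin L_P(v)\right)\le\exp\{-2\Delta^{1/3}\}.
$$
\item There is a Gibbs measure $\mu_P$ under which, for all $x\ne y$, the pair $(f(x),f(y))$ is within total variation distance $\exp\{-\Delta^{1/3}\}$ of uniform on $L_P(x)\times L_P(y)$. In particular the measures $\mu_P$ are distinct.
\end{enumerate}
\end{thm}

The group may be amenable or not, and need not be finitely presented. The graph may be recurrent, and may have large girth or large codegrees. The bound on the degree depends on nothing but $q$.

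There are two limits on any such theorem. Virtually cyclic groups must be excluded, as Corollary \ref{cor-ind} shows. A polynomial lower bound on $\Delta$ is also needed, since proper $q$-colorings have a unique Gibbs measure when $q>2\Delta$ \cite{SS}.

Our second result concerns finite graphs. Write $\vol(r)$ for the number of vertices in a ball of radius $r$, and consider the condition
\begin{equation}\label{growth}
\vol(r)\ge r^2/K\quad\mbox{for all integers }1\le r\le\diam(G),\qquad\mbox{where }K=\exp\{\Delta^{1/5}\}.
\end{equation}
It holds whenever $\diam(G)\le K$. For large $d$ it also holds for all the even tori $\Z_m^d$, whatever the value of $m$.

\begin{thm}\label{thm-finite}
Let $G$ be a finite, connected, bipartite, vertex-transitive graph of degree $\Delta\ge q^{C_0}$ that satisfies (\ref{growth}). All but a proportion $\exp\{-\Delta^{1/3}\}$ of the $H$-colorings of $G$ have at most $2|V|/\sqrt\Delta$ defects with respect to some pattern.
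\end{thm}

Both theorems extend to rational weights on the colors, by the blow-up of $H$ used in \cite{BW,EG}. The number $q$ is then the size of the blow-up.

\medskip

We prove the two theorems together. From now on $\Delta\ge q^{C_0}$, the graph $G$ satisfies (\ref{growth}), and a group $\Gamma$ of automorphisms acts transitively on $G$ with finite stabilizers. This covers Theorem \ref{thm-infinite}, because of an elementary theorem of Wilkie and van den Dries \cite{WvdD}: an infinite group in which some sphere of radius $r\ge1$ has at most $r$ elements is virtually cyclic. The graphs of Theorem \ref{thm-infinite} therefore have $\vol(r)\ge r^2/2$.

For finite $U$ set
$$
\ell_P(U)=\sum_{v\in U}\log|L_P(v)|,\qquad e_P(U)=\log|\Omega_P(U)|-\ell_P(U).
$$
Thus $e_P(U)$ is the entropy gained by allowing defects. Call a finite set $U$ {\em small} if $G$ is infinite or if $|V\setminus U|\ge|V|/\sqrt\Delta$. Call a non-empty set $\cB$ of colorings {\em $Q$-ordered on $W$} if each $v\in W$ is a $Q$-defect in at most a proportion $\Delta^{-9}$ of the members of $\cB$. Our main technical result says that a set of colorings with no ordered subset must pay for walls between phases.

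\begin{thm}\label{thm-walls}
Let $P$ be a pattern, $U$ a finite set and $\cA$ a non-empty subset of $\Omega_P(U)$. Suppose that either
\begin{itemize}
\item[(a)] $U$ is small and no subset of $\cA$ is $P$-ordered on $U$, or
\item[(b)] $U=V$ and no subset of $\cA$ is $Q$-ordered on $V$ for any pattern $Q$.
\end{itemize}
Then there are a partition $U=R\cup\bigcup_{Q\in\cM(H)}U_Q$ and a non-empty $\cB\subseteq\cA$ with the following properties.
\begin{enumerate}
\item\label{w1} Every edge leaving a set $U_Q$ ends in $R$, except that edges leaving $U_P$ may end outside $U$.
\item\label{w2} For each $Q$, the set $\cB$ is $Q$-ordered on $U_Q$, and $f|_{U_Q}\in\Omega_Q(U_Q)$ for all $f\in\cB$.
\item\label{w3} $\displaystyle\log|\cA|\le\ell_P(U)+\sum_Qe_Q(U_Q)-\Delta^{-4}|R|-2\Delta^{1/3}$.
\end{enumerate}
\end{thm}

Statement \ref{w3} has no error term proportional to $|U|$. Such a term, however small its coefficient, is what confines the entropy argument of \cite{EG} to tori of small side.

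To prove the theorem we ask yes-or-no questions about a uniform $f\in\cA$ until the color frequencies in every neighborhood are predictable. This resembles the pinning lemmas of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}. The new ingredient is the potential that pays for the questions. It is the least energy of a field that is uniformly close to the conditional marginals. This potential is convex, it ignores rare defects, and at the end it is bounded by the size of the walls that have been found. The use of a Dirichlet-type energy in place of contour geometry is in the spirit of \cite{DGRSY}.

To deduce the first two theorems we must compare the entropies of different phases. We follow Zahradn\'ik \cite{Zah} in singling out stable phases and inducting on volume. In place of the cluster expansion we use a random covering, of the ``dead leaves'' kind familiar in stochastic geometry.

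\medskip

Section \ref{sec-influence} gives consequences for particular models. Section \ref{sec-deduce} derives Theorems \ref{thm-infinite} and \ref{thm-finite} from Theorem \ref{thm-walls}, which is proved in Section \ref{sec-tech}. Section \ref{sec-open} lists some open problems.

\section{Long-range influence}\label{sec-influence}

Suppose that the patterns of $H$ are all equivalent under automorphisms of $H$ and interchange of the two classes. Then $\cM_G(H)=\cM(H)$, and every pattern has its own Gibbs measure.

Our first example is $H=K_q$. Its patterns are the ordered partitions of the colors into parts of sizes $\lfloor q/2\rfloor$ and $\lceil q/2\rceil$. Averaging the $\mu_P$ gives the following.

\begin{cor}\label{cor-col}
Let $G$ be as in Theorem \ref{thm-infinite}. The proper $q$-colorings of $G$ have at least $(1+{\bf 1}_{\{q~{\rm odd}\}})\binom{q}{\lfloor q/2\rfloor}$ Gibbs measures. There is a Gibbs measure $\mu$ such that for all $x\ne y$, up to an error $O(q\exp\{-\Delta^{1/3}\})$, we have $\mu(f(x)=1)=1/q$ and
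$$
\mu(f(x)=1\mid f(y)=1)=
\begin{cases}
\frac12\left(\frac1{\lfloor q/2\rfloor}+\frac1{\lceil q/2\rceil}\right)&\mbox{if $x$ and $y$ are in the same class,}\\
0&\mbox{otherwise.}
\end{cases}
$$
\end{cor}

In the spread-out lattice, two points of $\Z^d$ are adjacent if their $\ell_1$ distance is odd and at most $M$. This is a bipartite Cayley graph of $\Z^d$. Theorem \ref{thm-infinite} applies to it for every $d\ge2$ once $M$ is large in terms of $q$, and gives the long-range order predicted in \cite{PS1}.

Our second example is the hard-core model, in which an independent set $I$ has weight $\lambda^{|I|}$. Here we obtain a dichotomy.

\begin{cor}\label{cor-ind}
Let $\lambda=r/s$, with $r$ and $s$ positive integers, and let $G$ be an infinite bipartite Cayley graph of degree at least $(r+s)^{C_0}$. The hard-core model on $G$ at fugacity $\lambda$ has more than one Gibbs measure if and only if the group is not virtually cyclic.
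\end{cor}

\begin{proof}
Let $H$ consist of $r$ pairwise non-adjacent unlooped colors and $s$ looped colors adjacent to everything. The vertices with unlooped colors follow the hard-core model. There are two patterns, and they are interchanged by swapping the classes. If the group is not virtually cyclic, Theorem \ref{thm-infinite} gives two Gibbs measures that favor opposite classes.

If the group is virtually cyclic, each finite set is separated from infinity by infinitely many disjoint vertex sets of bounded size. Given two independent samples from Gibbs measures, almost surely one of these sets is vacant in both. So there is no infinite path of disagreement, and uniqueness follows from \cite{vdB}.
\end{proof}

Finally, the Widom--Rowlinson model has two patterns, interchanged by an automorphism of $H$. It therefore has at least two Gibbs measures on every graph covered by Theorem \ref{thm-infinite}.

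\section{Proofs of Theorems \ref{thm-infinite} and \ref{thm-finite}}\label{sec-deduce}

We first fix conventions for the rest of the paper. Logarithms are natural, and $\Ent$ denotes Shannon entropy. We write $N_v$ for the neighborhood of $v$, and $\partial W$ for the set of edges with exactly one end in $W$. The symbols $C$ and $1/c$ denote positive quantities bounded by fixed powers of $q$. The symbol $o(1)$ denotes a quantity of size at most $C\Delta^{-\kappa}$, for some absolute $\kappa>0$. Since $C_0$ is large, each such quantity is smaller than any $c$ with which it is compared. We set
$$
\delta=\Delta^{-10},\qquad\eps=\Delta^{-9}.
$$

Members of $\Omega_P(W)$ and $\Omega_P(W')$ can always be combined when $W$ and $W'$ are disjoint. Hence
\begin{equation}\label{super}
e_P(W)\ge0,\qquad e_P(W\cup W')\ge e_P(W)+e_P(W').
\end{equation}
Let $\Gamma_0$ be the subgroup of $\Gamma$ that preserves the classes. It is transitive on each class, and it preserves $e_P$. The other elements of $\Gamma$ interchange $e_{(A,B)}$ and $e_{(B,A)}$.

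Suppose that from every vertex we start a random path of length at most $r$, by a $\Gamma$-invariant rule. Let $w(e)$ be the expected number of these paths that use the edge $e$. The mass-transport principle \cite[Chapter 8]{LP} says that $\sum_yF(x,y)=\sum_yF(y,x)$ for every $\Gamma$-invariant $F\ge0$. It gives
\begin{equation}\label{transport}
\sum_{e\ni v}w(e)\le2r\qquad\mbox{for every }v.
\end{equation}
This yields an isoperimetric inequality, by the argument of Coulhon and Saloff-Coste \cite{CSC}.

\begin{lemma}\label{lem-iso}
If $Y$ is small then $|\partial Y|\ge\sqrt{|Y|}/K$.
\end{lemma}

\begin{proof}
We may assume $Y\ne\emptyset$. Let $Y'$ be the smaller of $Y$ and $V\setminus Y$, so that $|Y'|\ge|Y|/\sqrt\Delta$. Let $r$ be least with $\vol(r)\ge2|Y'|$. By (\ref{growth}), $r\le3\sqrt{K|Y'|}$.

Join each vertex to a uniform vertex of its $r$-ball by a uniform geodesic. A path started in $Y'$ crosses $\partial Y$ with probability at least $1/2$. So (\ref{transport}) gives $2r|\partial Y|\ge|Y'|/2$, which is more than we need.
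\end{proof}

For $f\in\Omega_P(U)$, let $s_v(f)$ be the size of the component of $v$ in the subgraph induced by the $P$-defects, with $s_v(f)=0$ if $v$ is not a defect. Say that $U$ is {\em $P$-tame} if $\E s_v(f)\le\delta$ for all $v\in U$ when $f$ is uniform on $\Omega_P(U)$. Define
$$
\pi_P=\sup\left(\{0\}\cup\left\{\frac{e_P(U)-\Delta^{-8}|\partial U|}{|U|}:U\ne\emptyset\mbox{ is $P$-tame}\right\}\right),\qquad\pi=\max_P\pi_P.
$$
We take $\cM_G(H)=\{P:\pi_P=\pi\}$. This set is non-empty and has the symmetries claimed in Theorem \ref{thm-infinite}.

\begin{lemma}\label{lem-cover}
For every pattern $P$ and every finite $W$, we have $e_P(W)\ge\pi_P|W|-\Delta^{-8}|\partial W|$.
\end{lemma}

\begin{proof}
By (\ref{super}) we may assume $\pi_P>0$. Let $U$ be $P$-tame with $e_P(U)>\Delta^{-8}|\partial U|$, and let $f$ be uniform on $\Omega_P(U)$. Order $U$ and put
$$
z_v=\Ent(f(v)\mid f(u),\ u<v)-\log|L_P(v)|.
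$$
Then $\sum_vz_v=e_P(U)$. Also $z_v\le\eps$, since $v$ is a defect with probability at most $\delta$.

We first claim that
\begin{equation}\label{piece}
e_P(Y)\ge\sum_{v\in Y}z_v-\eps|\partial Y|\qquad\mbox{for all }Y\subseteq U.
\end{equation}
Consider the defect components of $f$ that contain a vertex of $Y$ with a neighbor outside $Y$. Give each of their vertices a fixed color from its list. The restriction of the result to $Y$ lies in $\Omega_P(Y)$. To recover $f|_Y$ from it, we specify the defect component, with its colors, of each of at most $|\partial Y|$ vertices.

At most $(e\Delta)^s$ connected sets of size $s$ contain a given vertex. Also, among variables in $\{0,1,\ldots\}$ with a given mean, the geometric has the largest entropy. So each specification has entropy at most
$$
\Ent(s_v)+\log(e\Delta q)\,\E s_v\le C\delta\log\Delta\le\eps.
$$
Hence $\Ent(f|_Y)\le\log|\Omega_P(Y)|+\eps|\partial Y|$. The chain rule gives $\Ent(f|_Y)\ge\ell_P(Y)+\sum_{v\in Y}z_v$, and (\ref{piece}) follows.

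Next we compare the two classes. Every finite $Y$ satisfies $\big||Y\cap\cE|-|Y\cap\cO|\big|\le|\partial Y|/\Delta$. Since $\Delta^{-8}|\partial U|<e_P(U)\le\eps|U|$, each class contains at least a quarter of $U$. Let $z_\cE$ and $z_\cO$ be the averages of $z_v$ over $U\cap\cE$ and $U\cap\cO$, and put $z=(z_\cE+z_\cO)/2$. Both averages lie in $[-3\eps,\eps]$, because $e_P(U)\ge0$. So for every finite $Y$,
\begin{equation}\label{parity}
\big||Y\cap\cE|z_\cE+|Y\cap\cO|z_\cO-|Y|z\big|\le\eps|\partial Y|.
\end{equation}
In particular $z\ge(e_P(U)-\eps|\partial U|)/|U|$.

Now put the finitely many $\gamma\in\Gamma_0$ for which $\gamma U$ meets $W$ in a uniformly random order. Assign each $x\in W$ to the first $\gamma$ with $x\in\gamma U$, and let $W_\gamma$ be the set assigned to $\gamma$. For this $\gamma$, the vertex $\gamma^{-1}x$ is uniform on the part of $U$ in the class of $x$. By (\ref{super}), (\ref{piece}) and (\ref{parity}),
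$$
e_P(W)\ge|W|z-\eps|\partial W|-\eps\,\E\sum_\gamma|\partial W_\gamma|.
$$

Let $t$ be the order of a vertex stabilizer. For an edge $xy$, let $n_{xy}$ be the number of $\gamma\in\Gamma_0$ such that $\gamma U$ contains exactly one of $x$ and $y$. At least $t|U|/2$ of the sets $\gamma U$ contain $x$ or $y$. So an edge $xy$ inside $W$ has its ends assigned differently with probability at most $2n_{xy}/(t|U|)$. Since $\sum_{y\in N_x}n_{xy}=t|\partial U|$, we get
$$
\E\sum_\gamma|\partial W_\gamma|\le|\partial W|+4|W||\partial U|/|U|.
$$
Altogether
$$
e_P(W)\ge|W|\,\frac{e_P(U)-5\eps|\partial U|}{|U|}-2\eps|\partial W|.
$$
As $5\eps\le\Delta^{-8}$, taking the supremum over $U$ completes the proof.
\end{proof}

\begin{lemma}\label{lem-tail}
Let $U$ be small and $P$ a pattern. Suppose that every partition of $U$ satisfying statement \ref{w1} of Theorem \ref{thm-walls}, with $U_P\ne U$, also satisfies
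\begin{equation}\label{compare}
\sum_Qe_Q(U_Q)\le e_P(U)+2\Delta^{-7}|R|.
\end{equation}
Then $U$ is $P$-tame. Moreover each $v\in U$ is a $P$-defect with probability at most $\exp\{-2\Delta^{1/3}\}$ under the uniform measure on $\Omega_P(U)$.
\end{lemma}

\begin{proof}
Fix $v\in U$ and $s\ge1$, and suppose that $\cA=\{f\in\Omega_P(U):s_v(f)\ge s\}$ is non-empty. Hypothesis (a) of Theorem \ref{thm-walls} holds, since $v$ is a defect of every member of $\cA$. Take the partition and the set $\cB$ that the theorem provides, and put $Y=U\setminus U_P$.

By statement \ref{w2}, $v\in Y$. By the same statement, no vertex of $U_P$ with a neighbor in $Y$ is a defect of any $f\in\cB$. So the defect component of $v$ in such an $f$ lies inside $Y$, and $|Y|\ge s$. Every edge of $\partial Y$ meets $R$, so Lemma \ref{lem-iso} gives $\Delta|R|\ge\sqrt s/K$. Statement \ref{w3} and (\ref{compare}) now give
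$$
\frac{|\cA|}{|\Omega_P(U)|}\le\exp\left\{-2\Delta^{1/3}-\frac{\sqrt s}{2K\Delta^5}\right\}.
$$
The case $s=1$ is the second assertion. Summing over $s$ gives
$$
\E s_v\le CK^2\Delta^{10}\exp\{-2\Delta^{1/3}\}\le\delta.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem-upper}
For every pattern $P$ and every small $U$, we have $e_P(U)\le\pi|U|+\Delta^{-8}|\partial U|$.
\end{lemma}

\begin{proof}
Take a counterexample $(P,U)$ with $|U|$ least, and consider a partition as in Lemma \ref{lem-tail}. Some edge leaves $U$, so statement \ref{w1} shows that $U_Q\ne U$ for $Q\ne P$ as well. Statement \ref{w1} also gives $\sum_Q|\partial U_Q|\le|\partial U|+\Delta|R|$. By minimality,
$$
\sum_Qe_Q(U_Q)\le\pi|U|+\Delta^{-8}|\partial U|+\Delta^{-7}|R|<e_P(U)+\Delta^{-7}|R|.
$$
So Lemma \ref{lem-tail} applies, and $U$ is $P$-tame. But then $e_P(U)\le\pi_P|U|+\Delta^{-8}|\partial U|$ by the definition of $\pi_P$, a contradiction.
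\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-infinite}]
Let $P\in\cM_G(H)$ and let $U$ be finite. Consider a partition as in Lemma \ref{lem-tail}, and put $Y=U\setminus U_P$. Both $\sum_{Q\ne P}|\partial U_Q|$ and $|\partial Y|$ are at most $\Delta|R|$. Lemmas \ref{lem-upper} and \ref{lem-cover} give
$$
\sum_{Q\ne P}e_Q(U_Q)\le\pi|Y|+\Delta^{-7}|R|\le e_P(Y)+2\Delta^{-7}|R|.
$$
With (\ref{super}) this yields (\ref{compare}). Lemma \ref{lem-tail} now gives the first statement.

Let $\mu_P$ be a subsequential limit of the uniform measures on $\Omega_P(U)$ as $U$ increases to $V$. It is a Gibbs measure. With probability at least $1-2(\Delta+1)\exp\{-2\Delta^{1/3}\}$ there is no defect in $\{x,y\}\cup N_x\cup N_y$. Given this event, $(f(x),f(y))$ is uniform on $L_P(x)\times L_P(y)$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-finite}]
Let $\cA$ be the set of colorings that have more than $2|V|/\sqrt\Delta$ defects with respect to every pattern, and suppose that it is non-empty. Take $P\in\cM_G(H)$, and note that $\Omega_P(V)=\Hom(G,H)$. Hypothesis (b) of Theorem \ref{thm-walls} holds.

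Each resulting $U_Q$ is small. Otherwise, by statement \ref{w2}, the members of $\cB$ would have on average at most $|V|/\sqrt\Delta+\eps|V|$ defects with respect to $Q$. So Lemma \ref{lem-upper} and statement \ref{w3} give
$$
\log|\cA|\le\ell_P(V)+\pi|V|-2\Delta^{1/3}.
$$
Lemma \ref{lem-cover} with $W=V$ gives $\log|\Hom(G,H)|\ge\ell_P(V)+\pi|V|$, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm-walls}}\label{sec-tech}

We run a decision tree on a uniform element of $\cA$. Each leaf gives a partition of $U$, together with a number $g$ that measures the size of its walls. We show that the walls lower the entropy of the leaf by $cg$, while the entropy of the tree itself is only $C+o(1)\E g$.

\subsection{Entropy}

Write $h(t)=-t\log t-(1-t)\log(1-t)$, so that $h(t)\le t\log(e/t)$. We use subadditivity, the chain rule and two further standard facts. If a random color lies outside a non-empty set $S$ with probability $t$, then its entropy is at most
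\begin{equation}\label{fano}
\log|S|+h(t)+t\log q.
\end{equation}
Here $\log|S|$ may be replaced by the entropy of the color conditioned to lie in $S$. Also, by Pinsker's inequality, a distribution on $S$ at $\ell_\infty$ distance $d$ from uniform has entropy at most $\log|S|-2d^2$.

\subsection{An energy and a weighting of the edges}

A {\em field} is a finitely supported map $\varphi:V\to\mathbb R^{V(H)}$. We write $\|\varphi\|$ for its $\ell_2$ norm, and $|\cdot|$ for the $\ell_\infty$ norm on $\mathbb R^{V(H)}$.

Let $J$ be the least positive integer with $2^J\ge\diam(G)$, with $J=\infty$ if $G$ is infinite. Let $T_0\varphi(x)$ be the average of $\varphi$ over $N_x$, and put $\beta_0=\Delta$. For $1\le j\le J$, let $T_j\varphi(x)$ be the average of $\varphi$ over those vertices in the class of $x$ that are within distance $2^j$ of $x$, and let $\beta_j$ be their number. Define
$$
\cD(\varphi)=\sum_{j=1}^J\frac{\|\varphi-T_j\varphi\|^2}{2^jj^2},\qquad\sigma=\sum_{j=1}^J\frac{2^jj^2}{\beta_{j-1}}.
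$$
Then $\cD$ is a non-negative quadratic form, and $\cD(\varphi)\le4\|\varphi\|^2$. Let $\bar\varphi(v)$ be the average of $\varphi$ over the class not containing $v$, with $\bar\varphi=0$ if $G$ is infinite.

\begin{lemma}\label{lem-energy}
We have $\sigma\le C\Delta^{-2/5}$. For every field $\varphi$ and vertex $v$,
$$
|T_0\varphi(v)-\bar\varphi(v)|^2\le\sigma\cD(\varphi).
$$
\end{lemma}

\begin{proof}
By regularity, $\beta_j\ge\vol(2^j)/2$. For $r\le\diam(G)$ we have $\vol(r)\ge\Delta r/3$, as we see by taking the neighborhoods of every third vertex on a geodesic. Together with (\ref{growth}), this bounds the $j$th term of $\sigma$ by $\min\{12j^2/\Delta,\ 8Kj^22^{-j}\}$. Hence $\sigma\le C(\log K)^3/\Delta=C\Delta^{-2/5}$.

For the second claim, telescope:
$$
T_0\varphi(v)-\bar\varphi(v)=\sum_{j=1}^J\big(T_0T_1\cdots T_{j-1}(\varphi-T_j\varphi)\big)(v).
$$
Each row of $T_0\cdots T_{j-1}$ is a probability vector with entries at most $1/\beta_{j-1}$. So the $j$th term has size at most $\|\varphi-T_j\varphi\|/\sqrt{\beta_{j-1}}$. The Cauchy--Schwarz inequality completes the proof.
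\end{proof}

The energy $\cD$ has infinite range, but on piecewise constant fields it is controlled by a suitable weighting of the edges. For a labelling $\Pi$ of $V$, let $\partial\Pi$ be the set of edges whose ends have different labels. Let $y_j(x)$ be a uniform choice from the $\beta_j$ vertices that define $T_j\varphi(x)$.

\begin{lemma}\label{lem-weights}
There are edge weights $\omega'\ge0$, summing to $1$ at every vertex, such that every labelling $\Pi$ satisfies
$$
\sum_{j=1}^J\frac1{2^jj^2}\sum_x\Pr\big(\Pi(y_j(x))\ne\Pi(x)\big)\le4\omega'(\partial\Pi).
$$
\end{lemma}

\begin{proof}
Join each $x$ to $y_j(x)$ by a uniform geodesic, and let $w_j(e)$ be the expected number of these paths that use $e$. The inner sum is at most $w_j(\partial\Pi)$. The weighting $\sum_j2^{-j}j^{-2}w_j$ is $\Gamma$-invariant, so it has the same positive sum at every vertex. By (\ref{transport}) this sum is at most $4$. Divide by it to obtain $\omega'$.
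\end{proof}

We now fix $a=q^{-C_1}$, where $C_1$ is a sufficiently large absolute constant chosen before $C_0$. We set
$$
b=a/10,\qquad\omega_e=\frac{1-a}\Delta+a\,\omega'_e.
$$
The weights $\omega$ also sum to $1$ at every vertex.

\subsection{Pinned states}

Fix $P$, $U$ and $\cA$ as in the theorem. For $S\subseteq V(H)$, let $S^*$ be the set of colors adjacent to all of $S$. By maximality, a pattern $(A,B)$ has $A=B^*$ and $B=A^*$, so it is determined by either of its lists. Let $u_Q(x)$ be the uniform distribution on $L_Q(x)$. For $Q\ne Q'$ we have $|u_Q(x)-u_{Q'}(x)|\ge1/q$.

A {\em state} is a non-empty subset $\cB$ of $\cA$. In a state, $f|_U$ is uniform on $\cB$, and the vertices outside $U$ receive independent colors with laws $u_P(x)$. This makes $f$ an $H$-coloring of all of $G$. Let $m(x)$ be the law of $f(x)$ and $h_x$ its entropy. Let $\chi(x)$ be the point mass at $f(x)$ for $x\in U$, and let $\chi(x)=u_P(x)$ for $x\notin U$. Thus $\E\chi=m$.

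A state is {\em pinned} if, for every vertex $v$ and color $k$, each of the two events
\begin{equation}\label{deviate}
\pm\big(T_0\chi_k(v)-T_0m_k(v)\big)>a
\end{equation}
has probability at most $\delta$. In a pinned state define
$$
S_v=\{k:T_0m_k(v)>a\},\qquad L_v=S_v^*,
$$
and let $d_v$ be the $\ell_\infty$ distance from $m(v)$ to the uniform distribution on $L_v$.

Except with probability $2q\delta$ we have $|T_0\chi(v)-T_0m(v)|\le a$. In that case each $k\in S_v$ either appears on $N_v\cap U$, or lies in $L_P(y)$ for some $y\in N_v\setminus U$. Either way, $k$ is adjacent to $f(v)$. Therefore
\begin{equation}\label{inlist}
\Pr(f(v)\notin L_v)\le2q\delta\le\eps.
\end{equation}
In particular $S_v$ and $L_v$ are non-empty, and $|S_v||L_v|\le\eta$. By (\ref{fano}) and Pinsker's inequality,
\begin{equation}\label{hv}
h_v\le\log|L_v|-d_v^2+\eps.
\end{equation}

Call $v$ {\em regular} if $|S_v||L_v|=\eta$ and $d_v\le1/(2q)$. There is then a unique pattern $\Pi(v)$ whose list at $v$ is $L_v$. Let $I$ be the set of irregular vertices, and put $\Pi(v)=P$ for $v\in I$.

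Call $x$ {\em perfect} if some pattern $Q$ satisfies $|m(y)-u_Q(y)|\le b$ for all $y\in N_x\cup\{x\}$. In that case $S_x=L_Q(y)$ for $y\in N_x$, so $x$ is regular with $\Pi(x)=Q$ and $d_x\le b$. Adjacent perfect vertices have the same pattern. A perfect vertex that lies outside $U$, or has a neighbor outside $U$, has pattern $P$. Every vertex at distance at least $2$ from $U$ is perfect.

\subsection{The decision tree}

Start from the state $\cA$, with no vertex marked. If $G$ is finite, first reveal, for each class and each color $k$, which interval $[ib,(i+1)b)$ contains the average of $\chi_k$ over that class. This has entropy at most $C$. Then repeat the following steps, each time passing to the subset of the current state that agrees with the answer.
\begin{enumerate}
\item If the state is not pinned, choose an event (\ref{deviate}) of probability greater than $\delta$, and ask whether it occurs.
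\item If the state is pinned, mark every vertex that is not perfect. Marks are never removed. If some $v\in U$ within distance $2$ of a marked vertex has $\Pr(f(v)\notin L_v)>0$, choose one such $v$ and ask whether $f(v)\in L_v$. Otherwise stop.
\end{enumerate}
Choices are made by a fixed rule. Every question splits the state into two non-empty parts, so the process stops. Let $\cB$ be the random final state, which is pinned. By the chain rule,
\begin{equation}\label{chain}
\log|\cA|\le C+\E\sum_{\rm questions}h(p)+\E\log|\cB|,
\end{equation}
where $p$ is the conditional probability of the answer ``yes''.

Let $X$ be the final set of marked vertices, and let $R^+$ consist of $X$ and its neighbors. Every vertex outside $R^+$ is perfect in the final state. Using the final state, define
$$
R=R^+\cap U,\qquad U_Q=\{v\in U\setminus R:\Pi(v)=Q\},\qquad g=|I|+\omega(\partial\Pi)+\sum_{v\in R^+}d_v^2.
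$$
Statement \ref{w1} of the theorem follows from the properties of perfect vertices. By (\ref{inlist}), $\cB$ is $Q$-ordered on $U_Q$.

Now suppose that $v\in U_Q$ has a neighbor outside $U_Q$. If the neighbor is in $R$, then $v$ is within distance $2$ of $X$, so $f(v)\in L_Q(v)$ for all $f\in\cB$ by the stopping rule. Otherwise $Q=P$ and the neighbor is outside $U$, and the same conclusion holds because $\cB\subseteq\Omega_P(U)$. This proves statement \ref{w2}. It remains to find a final state that satisfies statement \ref{w3}.

\subsection{The cost of the questions}

Define the {\em potential} of a state by
$$
\Psi=\inf\big\{\cD(\varphi):\varphi\mbox{ is a field with }|\varphi(x)+u_P(x)-m(x)|\le b\mbox{ for all }x\big\}.
$$
We call such fields {\em feasible} for the state.

\begin{lemma}\label{lem-final}
In every final state, $\Psi\le Cg$.
\end{lemma}

\begin{proof}
Put
$$
\varphi_1(x)=u_{\Pi(x)}(x)-u_P(x),\qquad\varphi_2(x)=\big(m(x)-u_{\Pi(x)}(x)\big){\bf 1}_{\{x\in R^+\}}.
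$$
The field $\varphi_1+\varphi_2$ is feasible, since the vertices outside $R^+$ are perfect. We have $\|\varphi_2\|^2\le qg$. By convexity,
$$
\|\varphi_1-T_j\varphi_1\|^2\le2\sum_x\Pr\big(\Pi(y_j(x))\ne\Pi(x)\big).
$$
So Lemma \ref{lem-weights} gives $\cD(\varphi_1)\le8\omega(\partial\Pi)/a$. Hence $\cD(\varphi_1+\varphi_2)\le Cg$.
\end{proof}

\begin{lemma}\label{lem-step1}
The expected sum of $h(p)$ over the questions asked in step 1 is at most $o(1)\E g$.
\end{lemma}

\begin{proof}
Consider any question. Let $\varphi'$ and $\varphi''$ be feasible for the states reached on ``yes'' and ``no'' respectively. Then $\varphi=p\varphi'+(1-p)\varphi''$ is feasible for the current state, and
$$
p\cD(\varphi')+(1-p)\cD(\varphi'')=\cD(\varphi)+p(1-p)\cD(\varphi'-\varphi'').
$$
So no question decreases the expected potential.

Suppose now that the question is about an event (\ref{deviate}). The values of $T_0m_k(v)$ in the two new states differ by at least $a/(1-p)$. So $T_0\varphi'(v)$ and $T_0\varphi''(v)$ are at distance at least $a/(1-p)-2b$. On the other hand $\bar\varphi'(v)$ and $\bar\varphi''(v)$ are at distance at most $3b$. This is trivial if $G$ is infinite, and follows from the information revealed at the start if $G$ is finite. As $5b=a/2$, Lemma \ref{lem-energy} gives
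$$
\cD(\varphi'-\varphi'')\ge\frac{a^2}{4\sigma(1-p)^2}.
$$
The expected potential therefore rises by at least $pa^2/(4\sigma)$. Since $p>\delta$, we have $h(p)\le p\log(e/\delta)$.

So each $h(p)$ is at most $4\sigma a^{-2}\log(e/\delta)=o(1)$ times the expected rise in $\Psi$. The potential is non-negative, so summing over the tree and applying Lemma \ref{lem-final} gives the result.
\end{proof}

A vertex marked at one stage may be perfect at the end. The next lemma shows that the marks are nevertheless paid for on average.

\begin{lemma}\label{lem-marks}
$\E|X|\le C\Delta^2\,\E g$.
\end{lemma}

\begin{proof}
Fix $x$. Condition on reaching a given pinned state at which $x$ is first marked, and let $m^0$ denote the marginals in that state. For each pattern $Q$, let $F_Q$ be the event that the final marginals satisfy $|m(y)-u_Q(y)|\le b/2$ for all $y\in N_x\cup\{x\}$. These events are disjoint. Write $u'_Q$ for the common value of $u_Q$ on $N_x$.

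The final state is pinned. So, given $F_Q$, the vector $T_0\chi(x)$ lies within $a+b$ of $u'_Q$ with probability at least $1/2$. The present state is also pinned, so this vector lies within $a$ of $T_0m^0(x)$ with probability at least $1-\eps$. Since $4a+2b<1/q$, at most one $u'_Q$ is within $2a+b$ of $T_0m^0(x)$. The events $F_Q$ for all the other patterns therefore have total probability at most $2\eps$.

Moreover, no $F_Q$ has probability $1-b/2$ or more. If one did, then $x$ would be perfect in the present state, because $m^0$ is the expectation of the final $m$. So with probability at least $b/4$, none of the $F_Q$ occurs.

In that case, in the final state, one of three things happens. Either $N_x\cup\{x\}$ meets $I$, or an edge at $x$ lies in $\partial\Pi$, or some $y\in N_x\cup\{x\}\subseteq R^+$ has $d_y>b/2$. Each of these contributes at least $c/\Delta$ to $g$. Each term of $g$ is used by at most $\Delta+1$ vertices $x$, and summing over $x$ proves the lemma.
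\end{proof}

A question asked in step 2 has $h(p)\le h(2q\delta)\le\eps$. Both answers shrink the support of $f(v)$, so there are at most $q$ such questions at each vertex $v$. Their total cost is at most $2q\eps\Delta^2|X|$. Combining this with (\ref{chain}) and Lemmas \ref{lem-step1} and \ref{lem-marks}, we get
\begin{equation}\label{cost}
\log|\cA|\le C+o(1)\E g+\E\log|\cB|,\qquad\E|R^+|\le C\Delta^3\,\E g.
\end{equation}

\subsection{The entropy of a final state}

\begin{lemma}\label{lem-gain}
Every final state satisfies
$$
\log|\cB|\le\ell_P(U)+\sum_Qe_Q(U_Q)-cg+\eps|R^+|.
$$
\end{lemma}

\begin{proof}
Put $\hat h_v=h_v$ for $v\in R^+$, and $\hat h_v=\log|L_v|$ for other $v$. Outside $U\cup R^+$ we have $\hat h_v=\log|L_P(v)|$. Since $\omega$ sums to $1$ at each vertex,
\begin{equation}\label{edgesum}
\Sigma:=\sum_v\big(\hat h_v-\log|L_P(v)|\big)=\sum_{xy\in E}\omega_{xy}\big(\hat h_x+\hat h_y-\log\eta\big).
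\end{equation}
Both sums have finitely many non-zero terms. We estimate the right-hand side, writing $\alpha=1/(4q^2)$.

\medskip\noindent{\em Edges meeting $I$.}
Both ends of such an edge lie in $R^+$. If $x\in I$, then either $|S_x||L_x|\le\eta-1$ or $d_x^2>\alpha$. As $\eta\le q^2$, (\ref{hv}) gives $h_x+\log|S_x|\le\log\eta-\alpha+\eps$ in both cases. So for $y\in N_x$,
$$
h_x+h_y-\log\eta\le-\alpha+\eps+(h_y-\log|S_x|)_+.
$$
By the definition of $S_x$, every vertex $x$ satisfies
\begin{equation}\label{rare}
\frac1\Delta\sum_{y\in N_x}\Pr(f(y)\notin S_x)\le qa.
\end{equation}
Using (\ref{fano}), the concavity of $h$ and the definition of $\omega$, we obtain
$$
\sum_{y\in N_x}\omega_{xy}(h_y-\log|S_x|)_+\le h(qa)+(q+1)a\log q\le\alpha/8.
$$
The edges meeting $I$ have total weight at least $|I|/2$. So they contribute at most $-\alpha|I|/4$ to (\ref{edgesum}).

\medskip\noindent{\em Edges between regular vertices.}
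For regular $v$, (\ref{hv}) gives
$$
\hat h_v\le\log|L_v|+(\eps-d_v^2/8){\bf 1}_{\{v\in R^+\}}.
$$
Regular vertices have $d_v^2\le\alpha$, and the edges joining them to $I$ have total weight at most $|I|$. So the edges between regular vertices contribute at most
$$
\sum_{xy}\omega_{xy}\log\frac{|L_x||L_y|}{\eta}+\eps|R^+|-\frac18\sum_{v\in R^+\setminus I}d_v^2+\frac{\alpha|I|}8,
$$
where the first sum is over these edges.

The logarithm vanishes if $\Pi(x)=\Pi(y)$. If $\Pi(x)\ne\Pi(y)$ and $L_x\sim L_y$, then $|L_x||L_y|\le\eta-1$, and the logarithm is at most $-1/q^2$. Let $F$ be the set of remaining edges, those for which $L_x\sim L_y$ fails. On $F$ the logarithm is at most $2\log q$. Edges of $\partial\Pi$ that meet $I$ have total weight at most $|I|$, so we have shown that
\begin{equation}\label{sigmabound}
\Sigma\le-cg+\eps|R^+|+(2\log q+1)\,\omega(F).
\end{equation}

\medskip\noindent{\em The edges of $F$.}
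Let $xy\in F$. Both of its ends lie in $R^+$. Some $k\in L_x$ and $k'\in L_y$ are non-adjacent, and each of the events $f(x)=k$ and $f(y)=k'$ has probability at least $1/(2q)$. These events cannot occur together. So the mutual information of $f(x)$ and $f(y)$ is at least $-\log(1-\alpha)\ge\alpha$.

Also $k'\notin S_x$, so $\Pr(f(y)\notin S_x)\ge1/(2q)$. By (\ref{rare}), at most $2q^2a\Delta$ edges of $F$ meet any one vertex, and their total $\omega$-weight is at most $\theta:=(2q^2+1)a$. Thus $\omega/\theta$ is a fractional matching of the finite bipartite graph $F$, and so it is an average of matchings. Apply subadditivity with the ends of each matching edge grouped together, and average over the matchings. This gives
$$
\Ent(f|_{R^+})\le\sum_{v\in R^+}h_v-\frac\alpha\theta\,\omega(F)\le\sum_{v\in R^+}h_v-(2\log q+1)\,\omega(F),
$$
where the last step uses the choice of $a$.

\medskip

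Finally, by statement \ref{w2} and subadditivity,
$$
\log|\cB|+\ell_P(R^+\setminus U)=\Ent(f|_{U\cup R^+})\le\Ent(f|_{R^+})+\sum_Q\big(\ell_Q(U_Q)+e_Q(U_Q)\big).
$$
By the previous display and the definition of $\Sigma$, it follows that
$$
\log|\cB|\le\ell_P(U)+\sum_Qe_Q(U_Q)+\Sigma-(2\log q+1)\,\omega(F).
$$
Now apply (\ref{sigmabound}).
\end{proof}

\subsection{Completing the proof}

By (\ref{cost}), $(\eps+\Delta^{-4})\E|R^+|\le o(1)\E g$. So (\ref{cost}) and Lemma \ref{lem-gain} give
$$
\log|\cA|\le C+\ell_P(U)+\E\Big[\sum_Qe_Q(U_Q)-\Delta^{-4}|R|-\frac c2\,g\Big].
$$
Choose a final state in which the bracket is at least its expectation. If $g\ge\Delta^{3/8}$ then statement \ref{w3} holds, and we are done. We suppose that $g<\Delta^{3/8}$ and derive a contradiction.

By Lemma \ref{lem-energy}, $\sigma g=o(1)$. So the feasible field $\varphi=\varphi_1+\varphi_2$ from Lemma \ref{lem-final} satisfies $|T_0\varphi(v)-\bar\varphi(v)|=o(1)$ for all $v$. We claim that some pattern $Q$ satisfies
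\begin{equation}\label{flat}
|T_0m(v)-u_Q(y)|\le b+o(1)\qquad\mbox{for all $v$ and all $y\in N_v$.}
\end{equation}
If $G$ is infinite then $\bar\varphi=0$, and this holds with $Q=P$.

Suppose that $G$ is finite. Then $|V|\ge2\Delta$, so $g=o(1)|V|$, and the class averages of $\varphi_2$ are $o(1)$. The vertex $y_J(x)$ is uniform on the class of $x$, and $2^JJ^2\le\sigma|V|$. So the last term in Lemma \ref{lem-weights} gives
$$
\sum_x\Pr\big(\Pi(y_J(x))\ne\Pi(x)\big)\le4\sigma|V|\,\omega'(\partial\Pi)=o(1)|V|.
$$
Hence, on each class, $\Pi$ takes a single value on all but $o(1)|V|$ vertices. The two values agree, because $\omega(\partial\Pi)=o(1)|V|$. Taking $Q$ to be this value gives (\ref{flat}).

By (\ref{flat}), $S_v=L_Q(y)$ for $y\in N_v$, and so $L_v=L_Q(v)$ for every $v$. By (\ref{inlist}), $\cB$ is $Q$-ordered on $U$. This contradicts hypothesis (b). It also contradicts hypothesis (a), unless $G$ is finite and $Q\ne P$.

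In that last case, every $v\notin U$ has $d_v=|u_P(v)-u_Q(v)|\ge1/q$, and so is irregular. Since $U$ is small, this gives $g\ge|V|/\sqrt\Delta\ge2\sqrt\Delta$, which is again a contradiction. The proof of Theorem \ref{thm-walls} is complete.

\section{Discussion and open problems}\label{sec-open}

\subsection{Classifying the Gibbs measures}

On $\Z^d$, when all patterns are equivalent, Peled and Spinka \cite{PS1,PS2} prove more than long-range order. They show that the pattern measures are extremal, and that every periodic Gibbs measure of maximal entropy is a mixture of them. We have not proved this for general groups. It is natural to expect that on an amenable Cayley graph covered by Theorem \ref{thm-infinite}, the $\Gamma_0$-ergodic measures of maximal entropy correspond exactly to the members of $\cM_G(H)$.

Our definition of $\cM_G(H)$ is variational. It would be good to have a way to compute this set when $H$ has inequivalent patterns.

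\subsection{The dependence on the degree}

We have not optimized $C_0$ or the other exponents. On particular graphs, such as the tori of \cite{EG,JK} and the lattices of \cite{HP,PS1}, the known bounds are sharper than ours.

For an infinite Cayley graph that is not virtually cyclic, the proof of Lemma \ref{lem-energy} gives $\sigma=O(\Delta^{-1}\log^3\Delta)$. The argument then bounds the probability of a defect by $\exp\{-c\Delta/\log^3\Delta\}$. The main quantitative question is whether proper $q$-colorings have long-range order on all these graphs as soon as $\Delta\ge Cq$, for an absolute constant $C$.

\subsection{Other graphs}

Finite stabilizers are used for the mass transport in (\ref{transport}) and for the covering in Lemma \ref{lem-cover}. We expect Theorem \ref{thm-infinite} to hold for all bipartite vertex-transitive graphs of superlinear growth and large degree, but we have not treated graphs that have no transitive group with finite stabilizers.

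For finite graphs some condition like (\ref{growth}) is needed, since a blow-up of a sufficiently long even cycle is one-dimensional. It would be interesting to find the weakest growth condition under which Theorem \ref{thm-finite} holds.

\end{document}
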